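# Decay Without Survival: No Local Forcing of Finite Bandwidth Prevents Ionization by a Dipole Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an electron in three dimensions, bound by a potential with a Coulomb or Yukawa tail and driven by a linearly polarized electric field that is any nonzero finite sum of sinusoids. Inside a ball we allow an additional bounded forcing $w(x,t)$, periodic or not, restricted only by having finite bandwidth in $t$. We prove that the system ionizes completely: the time-averaged probability of finding the electron in any bounded region tends to zero. The convergence is uniform over all initial states and all forcings of given size and bandwidth, and no amplitude or frequency is exceptional. When the Hamiltonian is periodic, its Floquet spectrum is purely absolutely continuous and the survival probability itself tends to zero. Hydrogen in a monochromatic field of arbitrary strength is the simplest case. Finite bandwidth cannot be replaced by smoothness.

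## 1. Introduction

An atom in an oscillating electric field is expected to lose its electron sooner or later. For weak fields this is the content of Fermi's golden rule, which was justified for the dipole interaction by Yajima [2] and by Graffi and Yajima [3]. For strong periodic fields, general spectral theory [4] reduces the question to the absence of Floquet bound states, but does not decide it.

Such states can exist. Rokhlenko, Costin and Lebowitz [1] studied a one-dimensional model forced by delta functions arranged with the symmetry of a dipole. They found whole surfaces in parameter space on which a sinusoidal forcing holds the particle forever, even with no binding potential. Other examples are in [5,6]. The true dipole interaction was out of reach in [1]. It was therefore left open whether a real field always ionizes, and whether a well tuned local forcing can stop it.

The closest nonperturbative results are the following two. Costin, Lebowitz and Stucchio [7] proved complete ionization of the one-dimensional delta well by a dipole field that is a trigonometric polynomial. Costin, Lebowitz and Tanveer [8] proved it for the Coulomb potential under a radial, compactly supported, sinusoidal forcing with a profile of one sign. We know of no published result of this kind for dipole fields of arbitrary strength in three dimensions.

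Here we answer both questions for linear polarization. The field always ionizes, and nothing done in a bounded region with finite strength and finite bandwidth can prevent it.

## 2. The model

In units with $\hbar=2m=1$, the wave function on $\mathbb R^3$ obeys
$$i\partial_t\psi=\big[-\Delta+E(t)x_1+V(x,t)+w(x,t)\big]\psi. \tag{1}$$
We make three assumptions, in which $R\ge1$ is arbitrary.

1) *The field.* There are frequencies $0=\omega_0<\omega_1<\dots<\omega_l=\omega$, not necessarily commensurate, such that
$$E=\tfrac12\ddot c,\qquad c(t)=\sum_{j=1}^l\alpha_j\cos(\omega_jt+\theta_j),\qquad \alpha_j\in\mathbb R,\quad \alpha_l>0. \tag{2}$$

2) *The atom and its response.* We have
$$V(x,t)=V_0(x)+\sum_{j=1}^l\operatorname{Re}\big[V_j(x)e^{-i(\omega_jt+\theta_j)}\big]. \tag{3}$$
Here $V_1,\dots,V_l$ are bounded. The potential $V_0$ is real and satisfies $\|V_0f\|\le C\|f\|_{H^1}$, which allows Coulomb singularities. For $|x|\ge2R$, each $V_j$, $0\le j\le l$, is a superposition of Coulomb and Yukawa potentials:
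$$V_j(x)=\int_{|x'|\le R,\ m\ge0}\frac{e^{-m|x-x'|}}{|x-x'|}\,d\sigma_j(x',m),\qquad \int e^{-mR}d|\sigma_j|<\infty. \tag{4}$$
Every function that is harmonic outside a ball and vanishes at infinity has this form, as do the polarization tail $|x|^{-4}$ and the soft Coulomb potential. For $|x|<2R$ no further structure is assumed.

3) *The local forcing.* Fix any $w_0$ and $\Lambda$. The function $w$ belongs to the set $\mathcal W$ of real measurable functions on $\mathbb R^3\times\mathbb R$ that vanish for $|x|>R$, satisfy $|w|\le w_0$, and have Fourier transform in $t$ supported in $[-\Lambda,\Lambda]$.

**Theorem 1.** *For every $L<\infty$,*
$$\lim_{T\to\infty}\ \sup\ \frac1T\int_0^T\!\!\int_{|x|<L}|\psi(x,t)|^2\,dx\,dt=0. \tag{5}$$
*The supremum is over all $\|\psi(\cdot,0)\|\le1$, all phases $\theta_j$ and all $w\in\mathcal W$.*

**Theorem 2.** *If $E$, $V$ and $w$ have a common period, the propagator over one period has purely absolutely continuous spectrum. Consequently, for all $f,\psi(\cdot,0)\in L^2$ and all $L$,*
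$$\langle f,\psi(t)\rangle\to0,\qquad \int_t^{t+1}\!\!\int_{|x|<L}|\psi|^2\to0\qquad(t\to\infty).$$

Thus a forcing $U(x)\sin\omega't$ with bounded, compactly supported $U$, the analogue of the one in [1], cannot stabilize once a dipole field is present, however weak.

The bandwidth condition is essential. Take $V=0$ and $w(x,t)=v(x+c(t)e_1)$, where $v\in C_c^\infty$ and $-\Delta+v$ has a bound state. This $w$ is smooth, has bounded derivatives and is supported in a fixed ball. Equation (6c) below is then independent of time, so the electron stays bound.

The proof has four steps. In Section 3 we show that a failure of (5) produces a stationary ensemble of localized solutions. In Section 4 we show that, in any distant half-space, these solutions are Laplace transforms supported in a light cone. This lets us continue them to complex time in Sections 5 and 6, with a sharp bound away from the atom and a crude bound everywhere. In Section 7 the two bounds force the ensemble to vanish. The use of complex time together with the Phragmén–Lindelöf principle comes from [7], where the solution off the delta function is explicit.

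## 3. Reduction to stationary ensembles

*Gauges.* Put $W=V+w$. We multiply $\psi$ by the harmless phase $\exp(i\int_0^t\dot c^2/4)$ and define $u$ and $\phi$ by
$$\psi=e^{-i\dot c x_1/2}u,\qquad u(x,t)=\phi(x+c(t)e_1,t).$$
With $H_0=-\Delta+V_0$, equation (1) takes the equivalent forms
$$i\psi_t=(H_0+Q)\psi,\qquad Q=Ex_1-\tfrac14\dot c^2+W-V_0, \tag{6a}$$
$$iu_t=(-\Delta+i\dot c\,\partial_1+W)u, \tag{6b}$$
$$i\phi_t=(-\Delta+\widetilde W)\phi,\qquad \widetilde W(y,t)=W(y-c(t)e_1,t). \tag{6c}$$
By Bernstein's theorem, $w$ is entire in $t$ and $|w|\le w_0e^{\Lambda|\operatorname{Im}t|}$. The operator in (6b) is self-adjoint on $H^2$ and $C^1$ in $t$. It therefore generates a unitary propagator that preserves $H^2$.

*Compactness.* Let $\Omega$ be the set of triples $(\theta,w,f)$ with $\theta\in\mathbb T^l$, $w\in\mathcal W$ and $\|f\|\le1$. We give $w$ the weak-$*$ topology and $f$ the weak topology, so that $\Omega$ is compact and metrizable. Each point determines a solution of (6b) with $u(0)=f$.

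**Lemma 1.** *If points converge in $\Omega$, their solutions converge strongly in $L^2_{\rm loc}(\mathbb R^4)$, and weakly in $L^2(\mathbb R^3)$ locally uniformly in $t$.*

*Proof.* Work on a bounded time interval. Since $\widetilde W$ is uniformly bounded in $L^\infty_t(L^2+L^\infty)$, the Strichartz estimates [9] bound $\phi$ uniformly in $L^{8/3}_tL^4_y$.

Split $\widetilde W$ into a bounded part and a part of $L^2$ norm at most $\varepsilon$. By the same estimates, the second part contributes $O(\varepsilon)$ in $L^\infty_tL^2_y$ to Duhamel's formula for (6c). The remaining terms are bounded in $L^2_tH^{1/2}_{\rm loc}$ by the local smoothing of the free evolution [10], and their time derivatives are bounded in $H^{-2}$. Hence the solutions form a precompact set in $L^2_{\rm loc}$. They are also weakly equicontinuous in $t$.

Strong local convergence lets us pass to the limit in $wu$, so every limit point solves the limiting equation. Weak solutions in $L^\infty_tL^2$ are unique, by duality with $H^2$ solutions. ∎

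Time translation is therefore a continuous flow $S_t$ on $\Omega$, and $\int_0^1\int_{|x|<L}|u|^2$ is a continuous function on $\Omega$. Suppose (5) fails. A weak limit of averages along longer and longer orbit segments is then an invariant probability measure under which this function has positive mean. So Theorem 1 follows from the next statement.

**Proposition.** *Every $S_t$-invariant probability measure on $\Omega$ is concentrated on $f=0$.*

Fix such a measure, and write $\mathbb E$ for its expectation. Define the self-adjoint operator $\mathcal E$ on $L^2(\Omega)$ by $F\circ S_t=e^{-it\mathcal E}F$, as in the quasi-energy formalism of [11]. The values of $\psi,u,\phi$ at $t=0$ belong to $L^2(\Omega\times\mathbb R^3)$. They satisfy (6) weakly, with $i\partial_t$ replaced by $\mathcal E$. Constants below do not depend on the point of $\Omega$ unless we say so.

*The tail of the potential.* Given a real unit vector $n$, called the axis, split $z\in\mathbb C^3$ as $(z_n,z_\perp)$ and put
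$$D(z)=\operatorname{Re}z_n-|\operatorname{Im}z_\perp|,\qquad \mathcal C=\{(\mu,p)\in\mathbb R\times\mathbb R^2:\mu\ge|p|\}.$$
For a measure $\hat f$ on $\mathcal C$ set
$$f(z)=\int_{\mathcal C}e^{-\mu z_n+ip\cdot z_\perp}d\hat f,\qquad |f|_z=\int_{\mathcal C}\big|e^{-\mu z_n+ip\cdot z_\perp}\big|\,d|\hat f|. \tag{7}$$
Products of functions correspond to convolutions of measures. We have $|fg|_z\le|f|_z|g|_z$ and $|f|_z\le|f|_{D(z)n}$.

For $x_n>0$ and $\mu_p=\sqrt{p^2+m^2}$, Sommerfeld's formula reads
$$\frac{e^{-m|x|}}{|x|}=\int_{\mathbb R^2}\frac{e^{-\mu_px_n+ip\cdot x_\perp}}{2\pi\mu_p}\,dp=\int_m^\infty e^{-\mu x_n}J_0\big(\sqrt{\mu^2-m^2}\,|x_\perp|\big)\,d\mu. \tag{8}$$
By (4), $V$ thus has the form (7) in the half-space $x_n\ge2R$. For every axis and all complex $t$,
$$|V(\cdot,t)|_z\le \frac{Ce^{\omega|\operatorname{Im}t|}}{D(z)}\qquad\text{if }D(z)\ge2R. \tag{9}$$

## 4. The wave function far from the atom

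Fix an axis and regard $\phi$ as a function of $r=y\cdot n$ with values in $\mathcal K=L^2(\Omega\times\mathbb R^2)$. The operator $B=\mathcal E+\Delta_\perp$ is self-adjoint on $\mathcal K$. For $r$ larger than some $R_0$, equation (6c), the bound (9) and Cauchy's estimates give
$$\phi''+B\phi=\widetilde W(r)\phi,\qquad \|\widetilde W^{(j)}(r)\|\le C2^jj!\,r^{-1-j}. \tag{10}$$
All constants in this section are independent of the axis.

**Lemma 2.** *There is $L_0$ such that, for $L\ge L_0$ and all multi-indices $\alpha$,*
$$\|\partial^\alpha\phi\|_{L^2(\Omega\times\{|y|>L\})}\le C\,\alpha!\,(C/L)^{|\alpha|}e^{C\sqrt L}.$$

*Proof.* For $L>R_0$ put $\rho=(1-L/r)_+$, and let $N_k$ be the norm of $\rho^k\phi^{(k)}$ in $L^2((L,\infty);\mathcal K)$. Assume inductively that $N_0,\dots,N_k$ are finite for every $L>R_0$. The function $v=\phi^{(k)}$ solves
$$v''+(B-\widetilde W)v=f,\qquad f=\sum_{j=1}^k\binom kj\widetilde W^{(j)}\phi^{(k-j)}.$$
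The quantity $F=\|v'\|^2+\langle v,(B-\widetilde W)v\rangle$ satisfies
$$F'=2\operatorname{Re}\langle v',f\rangle-\langle v,\widetilde W'v\rangle,\qquad F=2\|v'\|^2-\tfrac12(\|v\|^2)''+\operatorname{Re}\langle v,f\rangle.$$
Let $\gamma(r)=\int_L^r\rho^{2k+2}$. Integrating $(\gamma F)'$ gives the virial identity
$$2\int\gamma'\|v'\|^2=\tfrac12\int\gamma'''\|v\|^2+\int\gamma\langle v,\widetilde W'v\rangle-\operatorname{Re}\int\langle\gamma'v+2\gamma v',f\rangle. \tag{11}$$

To justify this computation, first mollify $v$ in $r$ on a scale $\delta$. By (10), the commutator with $\widetilde W$ changes $r^2f$ by $O(\delta)$ in $L^2$. The mollified function and its derivatives lie in $L^2$, and by the equation so does its image under $B$. Hence $F\in L^1$. Since $\gamma\le r$, the boundary term vanishes along a sequence $r\to\infty$. We let $\delta\to0$ in the resulting estimate, which also proves $N_{k+1}<\infty$.

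Now
$$\gamma\le\frac{r^2\rho^{2k+3}}{(2k+3)L},\qquad \gamma'''\le\frac{(2k+2)^2}{L^2}\rho^{2k}.$$
So (10), (11) and the Cauchy–Schwarz inequality yield
$$N_{k+1}\le C\Big(\frac{k+1}L+\frac1{\sqrt L}\Big)N_k+\frac C{k+1}\sum_{j=1}^k\frac{k!}{(k-j)!}\Big(\frac2L\Big)^jN_{k-j}.$$
For a small fixed $\varepsilon$, the numbers $a_k=(\varepsilon L)^kN_k/k!$ therefore obey
$$a_{k+1}\le\Big(1+\frac{L}{(k+1)^2}\Big)\max_{j\le k}a_j.$$
Since $\prod_{k\ge1}(1+L/k^2)\le e^{\pi\sqrt L}$, the norm of $(n\cdot\nabla)^k\phi$ on $\{y\cdot n>2L\}$ is at most $k!(C/L)^ke^{\pi\sqrt L}$.

Cover $\{|y|>8L\}$ by the six cones $y\cdot n_0\ge|y|/2$, where $n_0=\pm e_j$. On each cone, a bound of the same form holds for $(\xi\cdot\nabla)^k\phi$ for all real $\xi$ with $|\xi-n_0|\le1/8$. The coefficients of a polynomial of degree $k$ are at most $C^k$ times its maximum on a fixed real ball. Applying this in $\xi$ proves the lemma. ∎

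The next step uses a Volterra equation for the Laplace transform, a device that goes back to Martin's work on Yukawa potentials [12]. Let $\mathcal K_2=L^2(\Omega;H^2(\mathbb R^2))$.

**Lemma 3.** *There is $a_1$ such that $\phi(r)$ extends holomorphically to $\operatorname{Re}r\ge a_1$, with*
$$\|\phi(r)\|_{\mathcal K_2}\le C\exp\big(C|\operatorname{Im}r|^{2/3}\big).$$

*Proof.* Fix a large $a$. By Lemma 2 and Taylor's formula, $\phi(a+\zeta)$ is holomorphic in a sector $|\arg\zeta|\le4\varepsilon$, with norm at most $Ce^{C|\zeta|^{1/2}}$. It is bounded for $\zeta\ge0$. Rotating the ray of integration shows that its Laplace transform $\Phi(\xi)$ is holomorphic for $\operatorname{Re}\xi>-2\varepsilon|\operatorname{Im}\xi|$, with $\|\Phi\|\le C|\xi|^{-1}e^{C/|\xi|}$.

By (8), $\widetilde W(a+\zeta)=\int_0^\infty e^{-\mu\zeta}M(\mu)\,d\mu$, where $M(\mu)$ has norm at most $Ce^{-\mu}$ on $\mathcal K_2$. So (10) gives, for $\xi^2\notin\mathbb R$,
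$$\Phi(\xi)=(\xi^2+B)^{-1}\Big[\xi\phi(a)+\phi'(a)+\int_0^\infty M(\mu)\Phi(\xi+\mu)\,d\mu\Big]. \tag{12}$$
On the half-line $\xi=-\kappa+i\eta$, $\kappa\ge\varepsilon|\eta|>0$, this is a Volterra equation, and $\|(\xi^2+B)^{-1}\|\le1/(2\kappa|\eta|)$. Its solution continues $\Phi$ to $\mathbb C\setminus(-\infty,0]$. The continuation is holomorphic: locally in $\xi$, the function $\mu\mapsto\Phi(\xi+\mu)$ solves a Volterra equation on a fixed interval, with kernel and data holomorphic in $\xi$.

To estimate it, put $I(\kappa)=\int_0^\infty e^{-\mu}\|\Phi(\xi+\mu)\|\,d\mu$. Then
$$I'=\|\Phi(\xi)\|-I\le\Big(\frac C{\kappa|\eta|}-1\Big)I+C\big(|\eta|^{-1}+|\eta|^{-2}\big).$$
The positive part of the coefficient of $I$ has integral at most $C/\eta^2$. By Gronwall's inequality and (12), $\|\Phi(\xi)\|\le C(1+\kappa)e^{C/\eta^2}$.

We may therefore move the inversion contour to the boundary of the $\delta$-neighbourhood of the negative axis. This continues $\phi(a+\zeta)$ to $\operatorname{Re}\zeta>0$ and bounds it by $C\exp(\delta|\zeta|+C/\delta^2)$ for $\operatorname{Re}\zeta\ge1$. The choice $\delta=|\zeta|^{-1/3}$ gives $Ce^{C|\zeta|^{2/3}}$.

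Finally let $a_1=a+1$, and recall that $\phi$ is bounded on the real axis. The Phragmén–Lindelöf principle in the two quadrants improves the bound to $C\exp(C|\operatorname{Im}\,(r-a_1)^{2/3}|)$. Since $|\operatorname{Im}(\zeta^{2/3})|\le|\operatorname{Im}\zeta|^{2/3}$ for $\operatorname{Re}\zeta\ge0$, the lemma follows. ∎

We remove the remaining growth with a weight. For $b\ge a_1$ put
$$\nu=\tfrac34,\qquad h_b(r)=(r-b+1)^\nu,\qquad g_b=e^{-h_b}\phi.$$
On $r>b$, equation (6c) becomes
$$\partial_tg_b=i\big[\Delta g_b+2h_b'\,\partial_rg_b+(h_b''+h_b'^2-\widetilde W)g_b\big]. \tag{13}$$
The functions $h_b'$ and $-h_b''$ are completely monotone, so they have the form (7), with measures carried by $p=0$. For $\operatorname{Re}z_n\ge b$ this gives $|h_b'|_z\le1$ and $|h_b''+h_b'^2|_z\le1$.

**Lemma 4.** *Almost surely $g_b$ has the form (7), with a density $\hat g_b$ supported in $\mathcal C$. With $T_0=2\pi/\omega$,*
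$$\mathbb E\sup_{|t|\le T_0}|g_b(\cdot,t)|_{(b+2)n}^2\le C\qquad\text{uniformly in }b.$$

*Proof.* By Lemma 3, $\|g_b(r)\|_{\mathcal K}\le Ce^{-|r-b|^\nu/C}$ for $\operatorname{Re}r\ge b$. The Paley–Wiener theorem gives a representation as in (7), but over the whole half-space $\mu\ge0$, with $\mathbb E\int e^{-2b\mu}|\hat g_b|^2\le C$.

To locate the support we use other axes and the flat tube argument of Malgrange and Zerner, much as in [13]. Let $f=\mathbb E[\vartheta\phi]$, where $\vartheta\in L^2(\Omega)$. Take a distant real point $x$ and a real unit vector $e$. Choose orthonormal $n_\pm$ whose span contains $e$, such that $x=|x|(n_++n_-)/\sqrt2$. Consider
$$F(\zeta_+,\zeta_-)=f\big((a_1+\zeta_+)n_++(a_1+\zeta_-)n_-\big)\,e^{-\zeta_+^\nu-\zeta_-^\nu}.$$
By Lemma 3, $F$ is bounded and holomorphic in either variable in the right half-plane when the other variable is positive.

Pass to the variables $\log\zeta_\pm$ and multiply by a Gaussian with any real centre. Shifting each contour in turn bounds the Fourier transform by $C\exp(-\frac\pi2\max|k_\pm|)$. Thus $F$ extends holomorphically to $|\arg\zeta_+|+|\arg\zeta_-|<\pi/2$, and it is bounded where this sum stays away from $\pi/2$. At the point $x+i\tau e$ the sum is at most $2\arctan\big(|\tau|/(|x|-\sqrt2a_1)\big)$.

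Consequently, for $\delta>0$, $e\perp n$ and large $r$, the function $\zeta\mapsto f(rn+y_\perp+\zeta e)$ is holomorphic in the strip $|\operatorname{Im}\zeta|\le(1-\delta)r$. It is bounded there by $C\exp\big(C(r+|y_\perp|+|\zeta|)^\nu\big)$.

Now let $p_0\ne0$, $\delta<|p_0|$ and $e=p_0/|p_0|$. Take $k(p)$ of Gevrey class $5/4$, supported in $|p-p_0|\le\delta$, and put $\chi(z)=\int e^{-ip\cdot z}k(p)\,dp$. For $\tau\ge0$,
$$|\chi(y_\perp-i\tau e)|\le Ce^{-\tau(|p_0|-\delta)}e^{-|y_\perp|^{4/5}/C}.$$
Since $4/5>\nu$, we can shift the contour by $\tau=(1-\delta)r$ to get
$$\Big|\int f(rn+y_\perp)\chi(y_\perp)\,dy_\perp\Big|\le C\exp\big(-(1-\delta)(|p_0|-\delta)r+Cr^\nu\big).$$
Up to the factor $(2\pi)^2e^{h_b(r)}$, this integral is the Laplace transform in $\mu$ of $\mathbb E[\vartheta\int\hat g_bk\,dp]$. A Laplace transform that is $O(e^{-\mu_1r})$ as $r\to+\infty$ comes from a function vanishing for $\mu<\mu_1$. Varying $\vartheta,k,p_0$ and $\delta$, we obtain $\hat g_b=0$ for $\mu<|p|$.

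By (13) and Young's inequality, $\mathbb E\int e^{-2(b+1)\mu}|\partial_t\hat g_b|^2\le C$. Sobolev's inequality in $t$ and the Cauchy–Schwarz inequality on $\mathcal C$ give the stated bound. ∎

## 5. Continuation to complex time

In terms of $\hat g_b$, the Laplacian in (13) is multiplication by $\mu^2-p^2$. By Lemma 4 this is nonnegative, so the equation is dissipative in the direction of increasing $\operatorname{Im}t$.

The other terms of (13) are convolutions with measures on $\mathcal C$. Hence the restriction of $\hat g_b$ to $\mu\le\mu_0$ solves a closed linear differential equation in $L^1$, whose coefficients are bounded operators, entire in $t$. This defines $\hat g_b(t)$ as a locally integrable function for all complex $t$.

Wherever $|g_b(\cdot,t)|_y<\infty$ and $\operatorname{Re}y_n\ge b$, we define $\phi(y,t)=e^{h_b(y_n)}g_b(y,t)$, and then $u$ and $\psi$ as in Section 3. The value does not depend on $b$. Indeed, for $b<b'$ the functions $e^{\pm(h_b-h_{b'})}$ have finite norm when $\operatorname{Re}y_n\ge b'$, and the identity $g_{b'}=e^{h_b-h_{b'}}g_b$ persists from real to complex $t$.

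Only finitely many axes will be used. Let $Y$ be the supremum of $b^{-1}|g_b(\cdot,t)|_{(b+2)n}$ over these axes, over integers $b\ge a_1$ and over real $|t|\le T_0$. By Lemma 4, $Y\in L^2(\Omega)$. From now on $t=t_0+is$, with $|t_0|\le T_0$ and $s\ge0$.

**Lemma 5.** *There is $R_1$ with the following property. Let $x\in\mathbb R^3$, and suppose that for one of the axes*
$$d(s'):=D\big(x+[c(t)-c(t_0+is')]e_1\big)-2(s-s')\ge R_1\qquad(0\le s'\le s). \tag{14}$$
*Then almost surely*
$$|u(x,t)|+|\nabla u(x,t)|\le CY(|x|+e^{\omega s})\exp\Big(2|\operatorname{Im}c(t)|^\nu+Cs+C\int_0^s\frac{e^{\omega s'}}{d(s')}\,ds'\Big). \tag{15}$$
*For a fixed axis, $u(x,t)$ and $\nabla u(x,t)$ are continuous on the set of such $t$ and holomorphic in its interior.*

*Proof.* Let $y=x+c(t)e_1+z$, where $z\in\mathbb C^3$ and $|z|\le1$. Put $b=\lfloor D(y)-2s\rfloor-2$. For large $R_1$, condition (14) at $s'=0$ gives $b\ge a_1$.

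We use a moving exponential weight, in the manner of [14]. Set $y(s')=y-2(s-s')n$, and let $N(s')$ be the norm $|g_b(\cdot,t_0+is')|_{y(s')}$ with the integral restricted to $\mu\le\mu_0$. Let $N^*(s')$ be the same integral with an extra factor $\mu$.

We differentiate $N$ using (13). The Laplacian contributes a nonpositive term. The motion of $y(s')$ contributes $-2N^*$, and the term $2h_b'\partial_r$ contributes at most $2N^*$. By (9) and (14), what remains gives
$$N'\le\big(1+Ce^{\omega s'}/d(s')\big)N,\qquad N(0)\le bY.$$
Integrate and let $\mu_0\to\infty$. We have $b\le C(|x|+e^{\omega s})$ and $|h_b(y_n)|\le2|\operatorname{Im}c(t)|^\nu+2s+6$. So the right side of (15) bounds $\phi(y,t)$, and Cauchy's estimate in $z$ bounds the gradient.

The case $z=-n$ shows that the truncated integrals converge locally uniformly in $t$. This gives continuity and holomorphy. ∎

We apply the lemma in two regions.

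*Far points.* Let $|x|\ge C_1e^{\omega s}$ with $C_1$ large, and choose $n=\pm e_j$ with $x\cdot n\ge|x|/2$. Since $|c|\le Ce^{\omega s}$ along the path, $d\ge R_1+e^{\omega s}$. Hence
$$|u(x,t)|+|\nabla u(x,t)|\le CY|x|\exp(Ce^{\omega s}). \tag{16}$$

*Fixed points beside the atom.* As $s\to\infty$, uniformly in the phases,
$$c(t)=\tfrac12\alpha_le^{\omega s-i\varphi}(1+o(1)),\qquad \varphi=\omega t_0+\theta_l,$$
and this relation may be differentiated. So there is $s_0$ such that, for $s\ge s_0$, the set where $c(t)$ is real consists of curves, one within distance $\pi/(20\omega)$ of each vertical line $\varphi\in\pi\mathbb Z$. We call these the *real curves*.

Fix $0<\beta\le\pi/8$, and call $t_0$ *good* if $|\cos\varphi|\ge\sin2\beta$. For good $t_0$ take $n=(\pm\cos\beta,\sin\beta,0)$, with the sign of $\cos\varphi$. Then
$$D(e^{-i\varphi}e_1)=|\cos\varphi|\cos\beta-|\sin\varphi|\sin\beta\ge\sin\beta.$$
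The function $D$ is positively homogeneous and superadditive. Integrating $\partial_sc$, we find for some $\kappa>0$
$$d(s')\ge x\cdot n+\kappa(e^{\omega s}-e^{\omega s'})-C.$$

Both axes have a positive second component. Let $O$ be a unit ball centred far out on the positive $x_2$-axis, inside $\{|x|\ge C_1e^{\omega s_0}\}$. Then (14) holds on $O$ for all good $t_0$ and all $s$, and the integral in (15) is at most $C(s+1)$. Thus
$$\sup_{x\in O}|u(x,t)|\le CY\exp\big(2|\operatorname{Im}c(t)|^\nu+C_0s\big)\qquad\text{if $t_0$ is good or } s\le s_0. \tag{17}$$
Continuations obtained from different axes agree on their overlaps, because they agree on an interval of real times.

## 6. Passing through the core

The bound (17) leaves out narrow vertical strips. To fill them we need a crude bound that holds for all complex times. This is where the finite bandwidth of $w$ is decisive.

Let $\mathcal X_L$ be the space of $v$ in the domain of the self-adjoint operator $\mathcal E-H_0$ that vanish for $|x|>L$, with the graph norm. For every bounded complex function $q$ on $\Omega\times\{|x|\le L\}$ we claim that
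$$\|v\|\le\exp\big(C(1+\|q\|_\infty)L^2\big)\,\|(\mathcal E-H_0-q)v\|,\qquad v\in\mathcal X_L. \tag{18}$$

This is a Carleman inequality with Gaussian weight, of the kind used in [15]. To prove it, truncate the spectrum of $\mathcal E$, which puts $v$ in $L^2(\Omega;H^2)$, and let $v_\tau=e^{\tau|x|^2}v$. Conjugation turns $\mathcal E+\Delta$ into the sum of the symmetric operator $\mathcal E+\Delta+4\tau^2|x|^2$ and the antisymmetric operator $-4\tau x\cdot\nabla-6\tau$. Their commutator and the uncertainty principle give
$$\|e^{\tau|x|^2}(\mathcal E+\Delta)v\|^2\ge8\tau\|\nabla v_\tau\|^2+32\tau^3\|xv_\tau\|^2\ge4\tau\|\nabla v_\tau\|^2+24\tau^2\|v_\tau\|^2.$$
The choice $\tau=C(1+\|q\|_\infty)$ absorbs both $V_0$ and $q$, and (18) follows.

**Lemma 6.** *Put $K=4\omega+\Lambda$. For every bounded set $O$ and all $s\ge0$,*
$$\|e^{s\mathcal E}\psi\|_{L^2(\Omega\times O)}\le\exp(Ce^{Ks}).$$

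*Proof.* It suffices to treat large $s$. Let $L=C_1e^{\omega s}+1$, and take a cutoff $\chi$ equal to $1$ for $|x|\le L-1$ and to $0$ for $|x|\ge L$. On the rectangle $|\operatorname{Re}z|<T_0$, $0\le\operatorname{Im}z\le s$, define
$$P_z=\mathcal E-H_0-Q(\cdot,z),\qquad F_z=[\Delta,\chi]\psi(\cdot,z).$$
The function $F_z$ involves only far points. By (16) it is continuous on the rectangle and holomorphic inside, with values in $L^2$, and $\|F_z\|\le\exp(Ce^{2\omega s})$.

The operators $P_z:\mathcal X_L\to L^2$ are entire in $z$, and by (18) they are bounded below. For real $z$, equation (6a) gives $\chi\psi(z)\in\mathcal X_L$ and $P_z\chi\psi(z)=F_z$.

Near each point of the rectangle $P_z$ has a holomorphic left inverse $G_z$. The vector $F_z$ lies in the range of $P_z$ exactly when $P_zG_zF_z-F_z=0$. This holomorphic function vanishes on the real side of the rectangle. By the identity theorem, applied from one neighbourhood to the next, it vanishes everywhere.

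Thus $P_z^{-1}F_z$ is a holomorphic continuation of $e^{-iz\mathcal E}\chi\psi$. Applying bounded spectral projections of $\mathcal E$ identifies its value at $z=is$ with $e^{s\mathcal E}\chi\psi$. Finally, $|Q(\cdot,z)|\le Ce^{(2\omega+\Lambda)s}$ for $|x|\le L$, so (18) gives the lemma. ∎

Apply the mean value inequality on unit boxes in the $t$-plane and sum over the boxes with suitable weights. It follows that almost surely $t\mapsto\psi(\cdot,t)\in L^2(O)$ is holomorphic in the upper half-plane, with a bound of the same form as in Lemma 6. The same holds for $u=e^{i\dot cx_1/2}\psi$:
$$\|u(\cdot,t)\|_{L^2(O)}\le C'\exp(Ce^{Ks}),\qquad |t_0|\le T_0,\quad s\ge1. \tag{19}$$
Here $C'$ may depend on the point of $\Omega$. This continuation agrees with that of Section 5 for $s\le s_0$, and hence on the good strips.

## 7. Decay of localized states

*Proof of the Proposition and of Theorem 1.* Choose $\beta<\pi\omega/(4K)$, and then $O$ as in Section 5. Take three consecutive real curves, the middle one belonging to the line $\varphi\in\pi\mathbb Z$ nearest to $t_0=0$. The region between the outer two lies in $|t_0|<T_0$ and contains the half-strip $|t_0|\le\pi/(4\omega)$, $s\ge s_0$.

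In this region the values of $t_0$ that are not good form two strips, each of width $4\beta/\omega<\pi/K$. On their sides, (17) bounds $u$ by $CY\exp(Ce^{\nu\omega s})$. By (19) and the Phragmén–Lindelöf principle, a bound $C'\exp(Ce^{\nu\omega s})$ holds inside them, and so in the whole region.

Now consider the part of the region between two adjacent real curves, with centre line $t_0=t_*$. On the curves $\operatorname{Im}c=0$. So (17) bounds $e^{iC_0t}u$ by $CY$ on the whole boundary. Multiply by
$$\exp\big(-\varepsilon e^{-7i\omega(t-t_*)/8}\big).$$
Since $\nu<7/8$ and $\frac78\omega|t_0-t_*|$ stays below a constant less than $\pi/2$, the product tends to zero as $s\to\infty$. The maximum principle, followed by $\varepsilon\to0$, gives $\|u(\cdot,t)\|_{L^2(O)}\le CYe^{C_0s}$. The constant $C'$ has disappeared, and $Y\in L^2(\Omega)$. Therefore
$$\|e^{s\mathcal E}u\|_{L^2(\Omega\times O)}\le Ce^{C_0s}\qquad(s\ge0). \tag{20}$$

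By (20), the spectral component of $u$ in $\mathcal E>C_0$ vanishes on $O$. By Lemma 2, $u$ is a real-analytic $L^2(\Omega)$-valued function on $G=\{|x|>R_2\}$, for some $R_2\ge2R$. We may assume $O\subset G$. So this component vanishes on all of $G$.

Suppose that $u\ne0$ on $\Omega\times G$, and let $\lambda\le C_0$ be the top of its $\mathcal E$-spectrum there. Choose $0<\delta<\omega-\omega_{l-1}$ and put
$$v=\mathbf 1_{(\lambda-\delta,\lambda]}(\mathcal E)u,$$
which is nonzero on $G$. Multiplication by $e^{\mp i\theta_j}$ shifts $\mathcal E$ by $\pm\omega_j$, and $w=0$ on $G$. When (6b) is projected onto $\mathcal E>\lambda+\omega-\delta$, only the terms containing $e^{-i\theta_l}$ remain:
$$\alpha_l\omega\,\partial_1v+V_lv=0\qquad\text{on }G. \tag{21}$$

By (4) and dominated convergence, $|x|V_l(x)$ has a limit as $|x|\to\infty$. On a line in $G$ parallel to $e_1$ we thus have $V_l(x_1)-V_l(-x_1)=o(1/x_1)$. Integrating (21) along the line gives, with norms in $L^2(\Omega)$,
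$$\|v(x_1)\|\,\|v(-x_1)\|=\|v(0)\|^2\,x_1^{o(1)}\qquad(x_1\to\infty).$$
The left side is integrable for almost every line, so $v$ vanishes on these lines. By analyticity $v=0$ on $G$, a contradiction.

Hence $\psi$ vanishes for $|x|>R_2$. Then (18), with $q=Q$, gives $\psi=0$. ∎

*Proof of Theorem 2.* Let $T$ be the period, $U(t)$ the propagator of (6c), and $U=U(T)$. Up to a phase, $U$ is unitarily equivalent to the propagator of (1) over one period. An eigenvector of $U$ would contradict Theorem 1.

Singular continuous spectrum is excluded by a standard commutator argument. We use the following consequence of [16, Theorem 2.7]. Let $A$ be self-adjoint and let $e^{-iaA}Ue^{iaA}$ be strongly $C^2$ in $a$. Suppose that, on the spectral subspace of an open arc, $U^*AU-A$ is bounded below by a positive constant plus a compact operator. Then $U$ has no singular continuous spectrum in that arc.

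Following [17], take
$$A=\tfrac12\big(y\cdot g(p)+g(p)\cdot y\big),\qquad g(p)=\frac p{1+p^2},\qquad p=-i\nabla.$$
Then $i[-\Delta,A]=2p^2/(1+p^2)$, and its commutator with $A$ is bounded.

Split $\widetilde W$ into a compactly supported part and a smooth part whose derivatives are $O(\langle y\rangle^{-1-|\alpha|})$. For each part, $\langle y\rangle[\widetilde W,A]$ and $[[\widetilde W,A],A]$ are bounded uniformly in $t$. For the smooth part this follows from the symbol calculus. For the other it holds term by term, because $A$ gains one derivative locally and $\widetilde W:H^1\to L^2$ is bounded. Duhamel's formula now gives the $C^2$ property and
$$U^*AU-A=\int_0^TU(t)^*\Big(\frac{2p^2}{1+p^2}+i[\widetilde W,A]\Big)U(t)\,dt.$$

By Lemma 1 the second term integrates to a compact operator. By the splitting used in the proof of that lemma, $U(t)-e^{it\Delta}$ is compact. So, modulo compact operators,
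$$U^*AU-A=\frac{2Tp^2}{1+p^2},\qquad \eta(U)=\eta(e^{-iTp^2})$$
for every continuous $\eta$ on the circle. If $\eta$ vanishes near $1$, then $\eta(e^{-iTp^2})$ vanishes for small $p$. This gives the required lower bound on every arc whose closure avoids $1$. Thus $U$ is purely absolutely continuous.

By the Riemann–Lebesgue lemma $U^k\to0$ weakly, and Lemma 1 gives the two stated limits. ∎

## 8. Concluding remarks

The survival found in [1] relies on a forcing that is confined to a bounded region. In three dimensions, once a dipole field extends to infinity, no forcing of finite strength and bandwidth can play the same role. Because (5) is uniform, the time needed to bring the average occupation of a ball below a given level depends on $w$ only through $R$, $w_0$ and $\Lambda$. This remains so even if $w$ is designed with full knowledge of the initial state.

The proof uses compactness and gives no rate of decay. Without periodicity it gives decay only in the time average. It treats a single electron, and it uses linear polarization through the real curves of Section 5. Elliptical polarization is not covered.

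## References

[1] A. Rokhlenko, O. Costin and J. L. Lebowitz, J. Phys. A **35**, 8943 (2002); arXiv:math-ph/0608031.

[2] K. Yajima, Commun. Math. Phys. **87**, 331 (1982).

[3] S. Graffi and K. Yajima, Commun. Math. Phys. **89**, 277 (1983).

[4] J. S. Møller and E. Skibsted, Adv. Math. **188**, 137 (2004).

[5] O. Costin, R. D. Costin, J. L. Lebowitz and A. Rokhlenko, Commun. Math. Phys. **221**, 1 (2001).

[6] P. D. Miller, A. Soffer and M. I. Weinstein, Nonlinearity **13**, 507 (2000).

[7] O. Costin, J. L. Lebowitz and C. Stucchio, Rev. Math. Phys. **20**, 835 (2008); arXiv:math-ph/0609069.

[8] O. Costin, J. L. Lebowitz and S. Tanveer, Commun. Math. Phys. **296**, 681 (2010); arXiv:math/0611818.

[9] K. Yajima, Commun. Math. Phys. **110**, 415 (1987).

[10] P. Constantin and J.-C. Saut, J. Amer. Math. Soc. **1**, 413 (1988).

[11] H. R. Jauslin and J. L. Lebowitz, Chaos **1**, 114 (1991).

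[12] A. Martin, Nuovo Cimento **14**, 403 (1959).

[13] K. Osterwalder and R. Schrader, Commun. Math. Phys. **42**, 281 (1975).

[14] C. Foias and R. Temam, J. Funct. Anal. **87**, 359 (1989).

[15] L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, Commun. Partial Differ. Equ. **31**, 1811 (2006).

[16] C. Fernández, S. Richard and R. Tiedra de Aldecoa, J. Spectr. Theory **3**, 271 (2013); arXiv:1112.0167.

[17] K. Yokoyama, Nagoya Math. J. **149**, 193 (1998).
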